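\documentclass{article}
\usepackage{amsmath,amssymb}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\DD}{\mathbb D}
\newcommand{\M}{\mathcal M}
\newcommand{\T}{\mathcal T}
\newcommand{\g}{\mathfrak g}
\newcommand{\tg}{\tilde{\mathfrak g}}
\newcommand{\ft}{\mathfrak t}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\tr}{\operatorname{tr}}
\newenvironment{proof}{\noindent{\it Proof.\ }}{\hfill$\Box$\medskip}
\newtheorem{Th}{THEOREM}[section]
\newtheorem{prop}[Th]{PROPOSITION}
\newtheorem{lem}[Th]{LEMMA}
\numberwithin{equation}{section}

\title{Large moduli of flat bundles on open algebraic manifolds come from curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We show that on a smooth quasi-projective variety every irreducible family of Zariski dense $PGL_r$-local systems of dimension greater than $r^2-1$ is pulled back from an orbifold curve. The monodromy at infinity is arbitrary and may vary in the family. The bound has the right order of growth, and there is a similar one for every simple group. As a consequence we compute, in every rank, the dimension of the moduli space of dense local systems on the complement of a hyperplane arrangement in which five hyperplanes meet in codimension two.
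\end{abstract}

\tableofcontents

\section{Introduction}

Let $U=X\setminus D$, where $X$ is a connected complex projective manifold and $D=\bigcup D_k$ has simple normal crossings. Fix a simple complex group $G$ of adjoint type, with Lie algebra $\g$. The flat $G$-bundles on $U$ with Zariski dense monodromy form a variety $\M(U,G)$; nothing is prescribed along $D$. Brylinski and Foth \cite{BF} showed that unitary flat bundles with given local monodromy form, when unobstructed, a K\"ahler manifold, just as they do on a punctured curve. One wants to know which of these moduli spaces are not already those of a curve.

A {\it pencil} is a surjective morphism $f$ from $U$ to a smooth curve, with connected general fibre. The bundles which are trivial on the general fibre form a closed subset $\M_f\subset\M(U,G)$, and this is the moduli space of an orbifold curve. We show that the rest of $\M(U,G)$ has dimension bounded in terms of $G$ alone. Let $\kappa$ be the least non-zero eigenvalue on $S^2\g$ of the Casimir operator, normalized to be $1$ on $\g$, and put
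$$c(G)=\max\{0,\ (2/\kappa-1)\dim G\}.$$

\begin{Th}\label{main}
Every irreducible component of $\M(U,G)$ of dimension greater than $c(G)$ is contained in $\M_f$ for some pencil $f$.
\end{Th}

One has $c(PGL_2)=0$ and $c(PGL_r)=r^2-1$ for $r\ge3$. The other values are
$$\begin{array}{c|c|c|c|c|c|c|c}
SO_7&PSO_r,\ r\ge8&PSp_{2r},\ r\ge2&G_2&F_4&E_6&E_7&E_8\\ \hline
14&(r-1)(r-4)/2&(2r+1)(r+2)&10&20&26&38&62
\end{array}$$
Unitary representations are real points of the representation variety. So a flat $PU(r)$-bundle with dense holonomy, at which the moduli space of \cite{BF} has real dimension greater than $r^2-1$, comes from a curve.

A family of flat bundles on $U$ has two kinds of parameters. Those which fix the local monodromy give harmonic $L_2$ forms, as in \cite{BF}. Those which move its eigenvalues, the {\it exponents}, do not, and we attach to them divisors with coefficients. From each kind we build a closed $2$-form with values in $S^2\g$. The Hodge index theorem bounds the square of this form from above, and the number of parameters bounds it from below. With more than $c(G)$ parameters in all, the two bounds force a semipositive class to have square zero. That class produces the pencil. No assumption on obstructions is made.

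The bound cannot be lowered by much more than a factor of two.

\begin{Th}\label{example}
For each $r\ge3$ there are a surface $U$ and a component of $\M(U,PGL_r)$ of dimension at least $\lfloor r^2/2\rfloor-r+3$ which lies in no $\M_f$.
\end{Th}

On the other hand $r^2-1$ is the dimension of the moduli space of the sphere with three punctures. For this reason Theorem \ref{main} gives exact formulas. It also bounds families of algebraic solutions of the isomonodromy equations, independently of the number of poles.

\begin{Th}\label{appl}
{\rm(a)} If $U$ has a non-constant morphism to a smooth curve of negative Euler characteristic, then $\dim\M(U,PGL_r)=\max_f\dim\M_f$ for all $r\ge2$.

{\rm(b)} Let $U$ be the complement of an arrangement of hyperplanes in a projective space of dimension at least two. Let $\mu$ be the largest number of them containing one subspace of codimension two. If $\mu\ge5$ then $\dim\M(U,G)=(\mu-2)\dim G$. If $\mu<5$ then $\dim\M(U,G)\le3\dim G$.

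{\rm(c)} Let $\Sigma$ be a hyperbolic curve of genus $g$ with $b$ punctures. Let $Z\subset\M(\Sigma,G)$ be an irreducible subvariety all of whose points have finite orbit under the mapping class group. If $\dim Z>c(G)$, then the universal punctured curve over a finite \'etale cover of $\mathcal M_{g,b}$ has a pencil $f$ such that the general point of $Z$ is the restriction of a point of $\M_f$.
\end{Th}

Theorem \ref{main} was known for $G=PGL_2$. That case is due to Simpson \cite{Si1} for projective $U$, to Corlette and Simpson \cite{CS} for quasi-unipotent monodromy at infinity, and to Loray, Pereira and Touzet \cite{LPT} in general. The analogue in rank one is Arapura's theorem \cite{Ar}. In higher rank Simpson \cite{Si1} found families which do not come from curves. Zuo \cite{Zu} showed that non-rigid dense representations of projective groups factor through varieties of dimension at most the rank of $G$; see \cite{JZ} for open varieties. These results bound the dimension of the variety, whereas ours bounds that of the family. We do not determine the best constant, and we do not treat non-algebraic K\"ahler manifolds.

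Several ideas are borrowed. The quaternionic structure on harmonic forms is that of Hitchin, Deligne and Fujiki \cite{Fu}, and its compatibility with the obstruction is modelled on Verbitsky \cite{Ve}. Contracting a quartic integral in two ways and using positivity is the device of the conformal bootstrap; compare \cite{KMP}. Other debts are noted where they occur.

\section{The moduli space and its pencils}

Write $\pi=\pi_1(U)$ and $n=\dim G$. From now on a representation is called dense if its image is Zariski dense. Such representations form a Zariski open subset $R$ of $Hom(\pi,G)$ \cite[Proposition 8.2]{AB}, which we give its reduced structure. The group $G$ acts freely on $R$, and $\M(U,G)=R/G$. We write $\tg$ for the adjoint local system of $\rho\in R$.

Two facts will be used often. A dominant morphism of smooth connected varieties has image of finite index on fundamental groups, so it preserves density. A normal subgroup of a dense subgroup of $G$ is trivial or dense.

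Let $f:U\to C$ be a pencil. The image in $\pi$ of the fundamental group of a general fibre is normal. The quotient $\pi_f$ is the orbifold fundamental group of $C$, the order of a point being the greatest common divisor of the multiplicities in its fibre (see for instance \cite{ACM}). We say that $\rho$ {\it comes from a curve} if it factors through some $\pi_f$. For this it is enough that $\rho$ is not dense on the general fibre. If $\M_f\ne\emptyset$ then the orbifold is hyperbolic, and there are only finitely many such pencils \cite[Proposition 2.8]{CS}.

\begin{lem}\label{descent}
A representation $\rho\in R$ comes from a curve in each of the following cases.

{\rm(a)} Its pull-back to a smooth connected variety by a dominant generically finite morphism comes from a curve.

{\rm(b)} $\dim U\ge3$, and its restriction to a general linear surface section $S$ comes from a curve.
\end{lem}
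\begin{proof}
(a) Suppose that a dense representation factors through a pencil. By the first fact above, the pencil contracts every smooth connected variety on which the representation has finite image.

After shrinking and taking a Galois closure and a Stein factorization, we may assume that the given morphism is an \'etale Galois cover of an open subset of $U$. By the remark just made, the Galois group permutes the general fibres of the pencil on the cover. So the pencil descends to a rational map $f$ from $U$ to a curve, with irreducible general fibre on which $\rho$ has finite image. Resolve $f$ by blowing up smooth centres, which does not change $\pi$. Then $\rho$ factors through the resulting pencil. By the same remark this pencil contracts the rational curves in the fibres of the blow-up, so $f$ is a morphism.

(b) By the Lefschetz theorem \cite{GM}, the pair $(U,S)$ is $2$-connected. Pass to finite \'etale covers $S'\subset U'$ such that $\rho$ factors through a surjection $\pi_1(S')\to\pi_1(C')$, induced by a pencil onto a curve whose completion has genus at least two. Then $H^1(U')=H^1(S')$ as mixed Hodge structures, and $H^2(U')\subset H^2(S')$. Thus two independent holomorphic forms on the completion of $C'$ give holomorphic forms $\alpha,\beta$ on a compactification of $U'$. The class of $\alpha\wedge\beta$ in $H^2(U')$ is zero, so $\alpha\wedge\beta=0$ \cite{De}.

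The theorem of Castelnuovo and de Franchis now gives a pencil on $U'$ along whose fibres $\alpha$ vanishes. The image in $\pi_1(C')$ of the group of its general fibre is finitely generated and normal. It has infinite index, since it is killed by the periods of $\alpha$. Hence it is trivial, and (a) applies.
\end{proof}

Theorem \ref{main} is trivial for curves. By the lemma and the finiteness of the set of pencils, it is enough to prove it for surfaces. {\it Until the end of Section 6, $X$ is a surface.} We denote the inclusion by $j:U\to X$.

\section{Harmonic bundles and $L_2$ forms}

Let $\omega_0$ be a K\"ahler form on $X$ and let $s_k$ be the canonical section of $\mathcal O(D_k)$. With $dd^c=\frac i{2\pi}\partial\bar\partial$, put
$$y_k=-\log\|s_k\|^2,\qquad \ell=1+\sum\log y_k,\qquad \omega=\omega_0-dd^c\ell .$$
We scale the Hermitian metrics so that $y_k\ge1$ and $\omega\ge\frac34\omega_0$. Then $\omega$ is a complete K\"ahler metric of Poincar\'e type on $U$, of finite volume.

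Let $\gamma_k$ be a loop around $D_k$ and $T_k=\Ad\rho(\gamma_k)$. In this section $\rho\in R$ is {\it quasi-unipotent}, that is, the eigenvalues of all the $T_k$ are roots of unity. The flat bundle has a tame, purely imaginary, pluriharmonic reduction to a maximal compact subgroup $K$ \cite{JZ}, \cite{Mo2}. This gives a conjugation $x\mapsto\bar x$ on $\tg$. Put $(x,y)=-\tr(\ad x\ad y)$, so that $(x,\bar y)$ is a Hermitian metric. The flat connection is
$$\DD=\DD'+\DD'',\qquad \DD'=\partial-\bar\theta,\qquad \DD''=\bar\partial+\theta .$$
Here $\nabla=\partial+\bar\partial$ is a $K$-connection, and the $(1,0)$-form $\theta$ satisfies $\nabla\theta=0$ and $[\theta,\theta]=0$. We use the same notation on any bundle $W$ associated with the complexification of a subrepresentation of a tensor power of $\operatorname{Lie}K$.

Near $D$, after extracting roots of the coordinates, the harmonic bundle is tame and nilpotent with trivial parabolic structure. We need three results of Mochizuki \cite{Mo1} on such bundles.
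\begin{itemize}
\item[(H1)] $\theta$ is bounded with respect to $\omega$.
\item[(H2)] Local sections of $j_*\tg$ are locally bounded on $X$. This is a case of the norm estimates.
\item[(H3)] At a double point of $D$, let $N_1(z),N_2(z)$ be the logarithms of the unipotent parts of the two local monodromies of the flat connection $\nabla+z^{-1}\theta-z\bar\theta$, $z\in\C^*$. There are a mixed twistor structure $\mathcal S$ and two morphisms $\mathcal S\to\mathcal S\otimes\mathcal O(2)$ whose fibres at $z$ are $N_1(z),N_2(z)$, up to a common non-zero factor.
\end{itemize}

The K\"ahler identities hold for $\DD',\DD''$ \cite{Si2}. Thus the Laplacian $\Delta$ of $\DD$ is twice that of $\DD'$ and twice that of $\DD''$, and it commutes with $\Lambda$. By a harmonic form we mean an $L_2$ form killed by $\Delta$. Since $\omega$ is complete, such a form is killed by $\DD'$, $\DD''$ and their adjoints, and Stokes' formula holds for integrable forms with integrable differential. Let $\Pi$ be the orthogonal projection onto harmonic forms. It kills $\DD\beta$ and $\DD''\beta$ whenever $\beta$ and the derivative in question are $L_2$. For closed $L_2$ forms of degree two with values in $W$, the number
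$$q(\alpha,\beta)=\int_U(\alpha\wedge\beta)$$
depends only on $\Pi\alpha$ and $\Pi\beta$.

For a form of type $(a,b)$ put $J\alpha=i^{a-b}\bar\alpha$. The operator $J$ is an antilinear isometry. It is compatible with products and brackets, and $J^2=(-1)^{\deg}$. One checks that $J\DD'=i\DD''J$ and $J\DD''=-i\DD'J$, so $J$ commutes with $\Pi$. For a closed $L_2$ form $\alpha$ of degree two we put $Q(\alpha)=q(\Pi\alpha,J\Pi\alpha)$. We call $\alpha$ {\it $J$-real} if $J\Pi\alpha=\Pi\alpha$; then $Q(\alpha)=q(\alpha,\alpha)$.

On complex covectors $J$ is a quaternionic structure. If $\beta=\phi+\bar\psi$ with $\phi,\psi$ of type $(1,0)$, then
\begin{equation}\label{bJb}
\beta\wedge J\beta=i\phi\wedge\bar\phi+i\psi\wedge\bar\psi-i\phi\wedge\psi-i\bar\phi\wedge\bar\psi .
\end{equation}
For two covectors one has
\begin{equation}\label{quat}
\beta\wedge J\beta\wedge\beta'\wedge J\beta'\ge0,
\end{equation}
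with equality exactly when they are dependent over the quaternions. Indeed, the left side is real and vanishes only in that case. The independent pairs form a connected set, and $(dz_1,dz_2)$ gives a positive value.

\begin{lem}\label{index}
Let $\alpha$ be a closed $L_2$ form of degree two with values in $W$. Suppose that $W$ has no non-zero flat section, or that $W=\C$ and $q(\alpha,\omega)=0$. Then $Q(\alpha)=-\|\Pi\alpha\|^2$.
\end{lem}
\begin{proof}
The section $\Lambda\Pi\alpha$ is harmonic, hence flat, hence zero. On primitive $2$-forms $J\alpha=-*\bar\alpha$.
\end{proof}

We shall multiply harmonic forms, so we need control of their growth. Call a smooth form {\it moderate} if its norm is bounded by a power of $\ell$ times a constant. Products of moderate forms are moderate, and moderate forms are $L_2$.

\begin{lem}\label{poisson}
For every bounded smooth section $\alpha$ of $\tg$ there is a section $f$ with $\Delta f=\alpha$ such that $f$ and $\nabla f$ are moderate.
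\end{lem}
\begin{proof}
On sections, $\Delta=\nabla^*\nabla+\Psi^*\Psi$ with $\Psi=\theta-\bar\theta$. If $D$ is empty, $\Delta$ is invertible. Otherwise exhaust $U$ by compact domains $U_\nu$ and solve $\Delta f_\nu=\alpha$ with zero boundary values. Let $\Delta_0$ be the non-negative Laplacian on functions. Kato's inequality gives $\Delta_0|f_\nu|\le|\alpha|$.

The function $\Delta_0\ell$ is a positive multiple of $2-\tr_\omega\omega_0$. On approaching $D$, one eigenvalue of $\omega_0$ relative to $\omega$ tends to zero and the other is at most $4/3$. So $\Delta_0\ell$ has a positive lower bound outside a compact set $B$. By the maximum principle,
$$|f_\nu|\le\sup_B|f_\nu|+C\ell$$
with $C$ independent of $\nu$. If the suprema were unbounded, a subsequence of $f_\nu/\sup_B|f_\nu|$ would converge to a non-zero bounded harmonic section. This section would be flat, which is impossible. Hence a subsequence converges to a solution $f=O(\ell)$.

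The metric $\omega$ has bounded geometry on local universal covers. There, by (H1), the operator $\Delta$ has uniformly bounded coefficients on a ball of fixed radius, in a $\DD$-flat frame which is orthonormal at the centre. Interior estimates give $\nabla f=O(\ell)$.
\end{proof}

\section{Deformations of a representation and of its exponents}

Let $V_k$ be a small tubular neighbourhood of $D_k$. The loop $\gamma_k$ is central in $\pi_1(V_k\cap U)$, so $T_k$ is a flat automorphism of $\tg$ over $V_k\cap U$. Let $\g_\chi$ be its generalized eigenspaces. A family of scalars $c_\chi$ acts on $\bigoplus\g_\chi$ as a derivation exactly when
\begin{equation}\label{deriv}
c_{\chi\chi'}=c_\chi+c_{\chi'}\quad\hbox{whenever }[\g_\chi,\g_{\chi'}]\ne0 .
\end{equation}
It is then $\ad\xi$ for a flat section $\xi$ over $V_k\cap U$. Since $\ad\xi$ is skew, $c_{1/\chi}=-c_\chi$. In particular $\xi$ commutes with every vector fixed by $T_k$.

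Let $\ft_k$ be the real vector space of these sections for which all $c_\chi$ are imaginary. The equations (\ref{deriv}) are real, so $\ft_k\otimes\C$ is the space of all solutions. Near a point of $D_k\cap D_l$, the elements of $\ft_k+\ft_l$ commute, and $(\ ,\ )$ is real and positive definite on this space. Let $P\subset\bigoplus\ft_k$ be the space of families $(\xi_k)$ such that
\begin{equation}\label{balance}
(\xi_l,\xi)\,D_l^2+\sum_{k\ne l}\ \sum_{p\in D_k\cap D_l}(\xi_k,\xi)_p=0\qquad\hbox{for all $l$ and all }\xi\in\ft_l .
\end{equation}
The space $P$ will account for the exponents.

The remaining deformations lie in $IH^1(X,\tg)$, by \cite{BF}. We need them to lie in the smaller group $H^1(X,j_*\tg)$, and the next lemma will give this.

\begin{lem}\label{conj}
Let $\rho\in R$ be quasi-unipotent. At a double point of $D$, the pair of matrices $(N_1(1),N_2(1))$ is conjugate in $GL_n(\C)$ to its complex conjugate.
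\end{lem}
\begin{proof}
Mixed twistor structures form a Tannakian category, and the fibre at a point of $\PP^1$ is a fibre functor \cite{Si3}. On the subcategory generated by $\mathcal S$ and $\mathcal O(2)$, the fibre functors at $1$ and $-1$ are isomorphic. By (H3), the pair at $z=1$ is therefore conjugate to a non-zero multiple of the pair at $z=-1$. The Tannaka group acts on the fibre of $\mathcal O(2)$ by a surjective character, so we may take the multiple to be $1$. Finally, the connection at $z=-1$ is the conjugate of $\DD$.
\end{proof}

\begin{prop}\label{point}
Let $R_0$ be a non-empty $G$-stable Zariski open subset of an irreducible component of $R$. There are a quasi-unipotent $\rho\in R_0$ and a subspace $\T\subset H^1(X,j_*\tg)\subset H^1(U,\tg)$ with the following properties:

{\rm(i)} $\dim R_0/G\le\dim_\C\T+\dim_{\mathbb R}P$;

{\rm(ii)} $[u,u]=0$ in $H^2(X,j_*\tg)$ for every $u\in\T$;

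{\rm(iii)} if $\T\ne0$, then $\theta$ is not everywhere nilpotent.
\end{prop}
\begin{proof}
Shrink $R_0$ so that it is smooth, the number of eigenvalues and the Jordan type of each $T_k$ are constant, and the map given by the characteristic polynomials of the $T_k$ has constant rank. Esnault and Kerz \cite{EK} proved that quasi-unipotent representations are Zariski dense in $Hom(\pi,G)$. So some fibre of this map consists of quasi-unipotent representations. Let $R_1$ be a connected component of that fibre. We shall choose $\rho\in R_1$ and let $\T$ be the tangent space of $R_1/G$ at $\rho$.

(i) Let the cocycle $t$ be tangent to an arc $\rho_s$ in $R_0$. The eigenvalues $\chi(s)$ of $T_k(s)$ are holomorphic in $s$. Their logarithmic derivatives at $s=0$ satisfy (\ref{deriv}), because a non-zero bracket stays non-zero. They define $a_k(t)\in\ft_k\otimes\C$, and $t$ is tangent to $R_1$ exactly when all $a_k(t)$ vanish.

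As the Jordan type is constant, $T_k(s)$ is holomorphically conjugate in $GL(\g)$ to the operator equal to $\chi(s)\chi(0)^{-1}T_k$ on $\g_\chi$. Hence
$$\ad t(\gamma_k)=\ad a_k(t)+A-T_kAT_k^{-1}$$
for some matrix $A$. It follows that $(t(\gamma_k),\xi)=(a_k(t),\xi)$ whenever $T_k\xi=\xi$. For $\xi\in\ft_l$, the map $\gamma\mapsto(t(\gamma),\xi)$ is a homomorphism on $\pi_1(V_l\cap U)$. In $H_1(V_l\cap U)$, the sum of $D_l^2\cdot\gamma_l$ and the loops around the other branches at the double points on $D_l$ is zero. So $(a_k(t))$ satisfies (\ref{balance}) and lies in $P\otimes\C$. This proves (i) at every point of $R_1$.

(ii) By Rosenlicht's theorem, the space of pairs of matrices is a finite union of $GL_n$-stable locally closed sets defined over $\Q$, on each of which the orbits are separated by invariant regular functions defined over $\Q$. Fix a double point of $D$. On a Zariski open subset of $R_1$, the pair $(N_1(1),N_2(1))$ lies in one of these sets. By Lemma \ref{conj} the invariant functions take real values on it, so they are constant. Thus, after shrinking $R_1$, the pair at each double point stays in one orbit.

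Along an arc $\rho_s$ in $R_1$ we can then make the pair constant by a holomorphic conjugation in $GL(\g)$. The semisimple parts of the monodromies give a representation of a fixed finite group which commutes with the pair, and averaging over that group makes it constant too. So the family $\tg_s$ is trivial on $V\cap U$ for all small open sets $V\subset X$. It is obtained from $\tg$ by a \v Cech cocycle $1+su+s^2w+\cdots$ with values in $j_*End(\tg)$. The cocycle identity shows that $u$ is a cocycle and that $u\cup u$ is a coboundary. Since $\g$ is a Lie subalgebra and a $G$-stable direct summand of $End(\g)$, we get $\T\subset H^1(X,j_*\tg)$ and (ii).

(iii) For nilpotent $\theta$ one has $|[\theta,\bar\theta]|\ge c|\theta|^2$ with $c>0$ depending only on $G$. The Ahlfors--Schwarz lemma then bounds $|\theta|$ on each holomorphic disc by a universal multiple of the Poincar\'e metric (see \cite[Lemma 2.7]{Si2}). If $\theta$ were nilpotent for all $\rho\in R_1$, each regular function $\tr\Ad\rho(\gamma)$ would be bounded on $R_1$, hence constant. Then $R_1/G$ would be a point. So if $\T\ne0$ we can choose $\rho$ with $\theta$ not nilpotent.
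\end{proof}

We fix $\rho$ and $\T$ as in this proposition for the next two sections.

\section{Two $2$-forms and their intersection numbers}

Let $H$ be the operator on $\g\otimes\g$ defined by
$$(H(x\otimes y),z\otimes w)=([x,z],[y,w]).$$
If $(e_a)$ is an orthonormal basis of $\operatorname{Lie}K$, then $H=\sum\ad e_a\otimes\ad e_a$. So $2-2H$ is the Casimir operator. We view $S^2\g$ inside $\g\otimes\g$ and put $I=\sum e_a\otimes e_a$ and $\tr(x\otimes y)=(x,y)$.

\begin{lem}\label{casimir}
Let $M$ be a $J$-real form with values in $S^2\tg$, and let $\eta=\tr M$. Then $Q(M)\le Q(\eta)/n$, with equality only if $\Pi M=\Pi\eta\cdot I/n$. If moreover $q(M,HM)=0$, then
$$Q(\eta)\le-c(G)\,Q(M).$$
\end{lem}
\begin{proof}
Write $M=\eta I/n+\sum M_\lambda$, where $\lambda\ge\kappa$ runs over the non-zero Casimir eigenvalues. Since $\rho$ is dense, Lemma \ref{index} gives $Q(M_\lambda)=-\|\Pi M_\lambda\|^2$. This proves the first assertion. Put $\epsilon=\max\{0,1-\kappa/2\}$. Then
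$$0=q(M,HM)=\frac{Q(\eta)}n+\sum\Big(1-\frac\lambda2\Big)Q(M_\lambda)\ge\frac{Q(\eta)}n+\epsilon\Big(Q(M)-\frac{Q(\eta)}n\Big).$$
It remains to note that $c(G)=n\epsilon/(1-\epsilon)$.
\end{proof}

Our first form $M$ comes from $\T$.

\begin{lem}\label{E}
Every class in $\T$ has a moderate harmonic representative. Choose these linearly, identify $\T$ with the space of representatives, and put $E=\T+J\T$. Then $\Pi[u,v]=0$ for all $u,v\in E$.
\end{lem}
\begin{proof}
The tensor product over $\C$ of $j_*\tg$ with the smooth de Rham complex of $X$ is a fine resolution of $j_*\tg$. So a class in $\T$ is represented by a form $u_0$ with $[u_0,u_0]=\DD w_0$, where $u_0$ and $w_0$ are locally finite sums of terms $\xi\beta$. Here $\xi$ is a section of $j_*\tg$ and $\beta$ is smooth on $X$. Since $\DD''\xi=[\theta+\bar\theta,\xi]$, (H1) and (H2) show that $u_0$, $w_0$ and $\DD''u_0$ are bounded. By the K\"ahler identities so is $\DD^*u_0$.

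Solve $\Delta f=\DD^*u_0$ by Lemma \ref{poisson}. Then
\begin{equation}\label{rep}
u=u_0-\DD f
\end{equation}
is moderate and harmonic. Moreover $[u,u]=\DD(w_0-2[f,u_0]+[f,\DD f])$, so $\Pi[u,u]=0$.

The bracket of $1$-forms is symmetric, so $J[u,Ju]=-[u,Ju]$. The Jacobi identity gives
$$([u,u]\wedge[Ju,Ju])+2([u,Ju]\wedge[u,Ju])=0 .$$
Thus $2Q([u,Ju])=Q([u,u])=0$, and $\Pi[u,Ju]=0$ by Lemma \ref{index}. Polarizing, we get $\Pi[u,v]=\Pi[u,Jv]=0$ for $u,v\in\T$. Applying $J$ gives $\Pi[Ju,Jv]=0$.
\end{proof}

By (\ref{bJb}), $q((u\wedge Jv),\omega)$ is a positive Hermitian form on $E$. Let $u_1,\dots,u_e$ be an orthonormal basis, $e=\dim_\C E$, and put
$$M'=\sum u_i\otimes Ju_i,\qquad\eta'=\tr M',$$
where $\otimes$ includes the exterior product of forms. The sum does not depend on the basis. Using the basis $(Ju_i)$ we find $M'=-\sum Ju_i\otimes u_i$. Therefore $M'$ has values in $S^2\tg$ and $JM'=M'$.

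\begin{lem}\label{interior}
One has $q(M',HM')=0$ and $Q(\eta')\ge0$. If $e>0$ then $Q(M')\ge-Q(\eta')/e$.
\end{lem}
\begin{proof}
For moderate harmonic $1$-forms $u,v$, the definition of $H$ gives
\begin{equation}\label{Huv}
q(u\otimes Ju,H(v\otimes Jv))=-Q([u,v]).
\end{equation}
So the first assertion follows from Lemma \ref{E}. The second follows from (\ref{quat}).

Put $g_{ij}=(u_i\wedge Ju_j)$, so that $Jg_{ij}=-(Ju_i\wedge u_j)$. Pairing the two expressions for $M'$ with each other gives
$$Q(M')=\sum_{i,j}\int_U(u_i\wedge Ju_j)\wedge(Ju_i\wedge u_j)=-\sum_{i,j}Q(g_{ij}).$$
Write $g_{ij}=\delta_{ij}\eta'/e+g^0_{ij}$. Then $\sum g^0_{ii}=0$ and $q(g^0_{ij},\omega)=0$. Hence $\sum Q(g_{ij})=Q(\eta')/e+\sum Q(g^0_{ij})\le Q(\eta')/e$ by Lemma \ref{index}.
\end{proof}

The second form comes from $P$. Choose a smooth non-decreasing function $\varphi$, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. For large $\nu$ put
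$$\tau_k=d\big(\varphi(y_k/\nu)\,d^cy_k\big)=\varphi(y_k/\nu)\,dd^cy_k+\nu^{-1}\varphi'(y_k/\nu)\,dy_k\wedge d^cy_k .$$
This form is smooth on $X$, is supported in $V_k$, and is a Thom form of $D_k$. Its support has volume $O(1/\nu)$. The first term is bounded, and the second is non-negative and of norm $O(\nu)$.

\begin{lem}\label{real}
For $\xi\in\ft_k$, the form $(\xi\otimes\xi)\tau_k$ is $J$-real, and its harmonic part does not depend on $\nu$. Moreover $\xi$ is bounded, and $\|(\xi-\bar\xi)\tau_k\|\to0$ as $\nu\to\infty$.
\end{lem}
\begin{proof}
The eigenvalues of $T_k$ satisfy $\bar\chi=1/\chi$, so $c_{\bar\chi}=\overline{c_\chi}$. Hence $\ad\xi$ is a polynomial in $T_k$ with real coefficients. The circle around $D_k$ through a given point has length $O(1/y_k)$. By (H1), $T_k$ differs by $O(1/y_k)$ from the holonomy of $\nabla$ along this circle, which is real and unitary. So $\xi$ is bounded and $\xi-\bar\xi=O(1/y_k)$. Therefore $\|(\xi-\bar\xi)\tau_k\|=O(\nu^{-1/2})$.

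Changing $\nu$ changes $\tau_k$ by the differential of a smooth form supported in $V_k$, so the harmonic part is unchanged. Letting $\nu\to\infty$ shows that it is fixed by $J$.
\end{proof}

Let $m=\dim P$ and let $a_k:P\to\ft_k$ be the projections. Given a Euclidean structure on $P$, write a singular value decomposition $a_k=\sum_i\sigma_i\,\xi_i\otimes t_i$, with $\sigma_i>0$ and orthonormal families $\xi_i\in\ft_k$, $t_i\in P$. Put
$$M_k=\sum\sigma_i\,\xi_i\otimes\xi_i,\qquad\Gamma_k=\sum\sigma_i\,t_i\otimes t_i,\qquad b_k=\sum\sigma_i .$$
Thus $M_k=(a_ka_k^*)^{1/2}$ and $\Gamma_k=(a_k^*a_k)^{1/2}$, and $b_k$ is the trace norm $\|a_k\|_1$.

We choose the Euclidean structure as Lewis does in \cite{Le}. The function $h\mapsto\sum(D_k\cdot\omega_0)\|a_kh\|_1$ on $SL(P)$ is smooth and proper. After changing the structure we may assume that it has a minimum at $1$. The derivative of $\|a_kh\|_1$ there in the direction $A$ is $\tr(\Gamma_kA)$. So
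\begin{equation}\label{lewis}
\sum(D_k\cdot\omega_0)\,\Gamma_k\ \hbox{ is a scalar matrix.}
\end{equation}
Put
$$M''=\sum M_k\tau_k,\qquad\eta''=\tr M'',\qquad Z=\sum b_kD_k .$$
Then $M''$ is $J$-real and $Q(\eta'')=Z^2$. For $t\in P$ we also put $Z_t=\sum|a_kt|\,D_k$, where $|\xi|^2=(\xi,\xi)$ for $\xi\in\ft_k$.

\begin{lem}\label{boundary}
The divisors $Z_t$ and $Z$ are nef, and $q(M'',HM'')=0$. If $m>0$ then $Q(M'')\ge-Z^2/m$.
\end{lem}
\begin{proof}
Apply (\ref{balance}) to $t$ with $\xi=a_lt$. The Cauchy--Schwarz inequality gives $Z_t\cdot D_l\ge0$ when $a_lt\ne0$, so $Z_t$ is nef. Next apply (\ref{balance}) to the pairs $(t_i,\xi_i)$ in the decomposition of $a_l$, and add. Since $\sum_i(a_kt_i,\xi_i)\le\|a_k\|_1$, with equality for $k=l$, we get $Z\cdot D_l\ge0$. The equality $q(M'',HM'')=0$ holds because $\ft_k$ and $\ft_l$ commute wherever both are defined.

Let $\Gamma=\sum\Gamma_k[D_k]\in S^2P\otimes H^{1,1}(X)$. By (\ref{lewis}) its trace-free part is orthogonal to $\omega_0$. The Hodge index theorem gives $\Gamma^2\le Z^2/m$.

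Now consider a point $p\in D_k\cap D_l$, and use primes for the decomposition of $a_l$. Then
\begin{equation}\label{AY}
(M_k,M_l)_p+(\Gamma_k,\Gamma_l)-2(a_k,a_l)_p=\sum_{i,j}\sigma_i\sigma'_j\big((\xi_i,\xi'_j)_p-(t_i,t'_j)\big)^2\ge0 .
\end{equation}
This is the inequality of Araki and Yamagami \cite{AY}. For $k=l$ the left side is zero, so the sign of $D_k^2$ plays no role. Add (\ref{AY}) over all $k,l,p$, counting the diagonal terms with weight $D_k^2$. The terms $(a_k,a_l)$ add up to zero by (\ref{balance}). We obtain $Q(M'')+\Gamma^2\ge0$.
\end{proof}

\begin{lem}\label{cross}
One has $q(M',M'')\ge0$ and $q(M',HM'')=0$.
\end{lem}
\begin{proof}
We may replace $M''$ by $(\xi\otimes\xi)\tau_k$ with $\xi\in\ft_k$. Put $\beta_i=(\xi,u_i)$. By Lemma \ref{real},
$$q(M',(\xi\otimes\xi)\tau_k)=\lim_{\nu\to\infty}\sum_i\int_U\beta_i\wedge J\beta_i\wedge\tau_k .$$
The first term of $\tau_k$ contributes nothing in the limit. The second contributes a non-negative number, by (\ref{bJb}).

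Next consider the skew form on $E$
$$B(u,v)=q(u\otimes v,H(\xi\otimes\xi)\tau_k)=\int_U([u,\xi]\wedge[v,\xi])\wedge\tau_k .$$
Let $u\in\T$ be written as in (\ref{rep}). Near $D_k$ the form $u_0$ takes values in the vectors fixed by $T_k$, so $[u_0,\xi]=0$ and $[u,\xi]=-\DD[f,\xi]$. Stokes' formula gives $B(u,v)=0$ for all $v$. By Lemma \ref{real} we also have $B(Ju,Jv)=\overline{B(u,v)}$. Hence $B=0$ on $E=\T+J\T$.
\end{proof}

\begin{prop}\label{alternative}
If $e+m>c(G)$, then either $m>0$ and $Z^2=0$, or $e>0$ and $Q(\eta')=0$.
\end{prop}
\begin{proof}
Suppose that neither holds. Multiply $M'$ and $M''$ by positive constants so that $Q(\eta')=e^2$ and $Q(\eta'')=m^2$. Put $M=M'+M''$ and $\eta=\eta'+\eta''$. Lemmas \ref{interior}, \ref{boundary} and \ref{cross} give
$$q(M,HM)=0,\qquad Q(M)\ge-(e+m).$$
By Lemma \ref{index}, $q$ is Lorentzian on the scalar harmonic forms fixed by $J$. Both $\Pi\eta'$ and $\Pi\eta''$ lie in the closed positive cone which contains $\omega$. So $q(\eta',\eta'')\ge em$ and $Q(\eta)\ge(e+m)^2$. Lemma \ref{casimir} now gives $(e+m)^2\le c(G)(e+m)$, a contradiction.
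\end{proof}

\section{The construction of the pencil}

We treat the two cases of Proposition \ref{alternative} in turn. The covering argument in the first is taken from \cite{LPT}.

\begin{prop}\label{pencil1}
If $m>0$ and $Z^2=0$, then $\rho$ comes from a curve.
\end{prop}
\begin{proof}
Take a unit vector $t\in P$. Then $0\ne Z_t\le Z$. Both divisors are nef, so $Z_t^2\le Z_t\cdot Z\le Z^2=0$. Hence $Z_t\cdot D_l=0$ for every component $D_l$ of $Z_t$. This is the case of equality in the Cauchy--Schwarz inequalities of Lemma \ref{boundary}, so the sections $a_kt/|a_kt|$ agree at the double points of $Z_t$.

Let $Z_0$ be a connected component of $Z_t$. We have found a non-zero flat section $\xi$ of $\tg$ over $V\cap U$, where $V$ is a connected neighbourhood of $Z_0$. The equations $Z_0\cdot D_l=0$, $D_l\subset Z_0$, are rational. So we may replace $Z_0$ by an integral effective divisor with the same support which satisfies them.

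The $\pi$-orbit of $\xi$ is infinite. The coordinates of $\xi$ and the entries of $\Ad\rho(\pi)$ lie in a finitely generated ring. In a suitable finite quotient of this ring, three points of the orbit remain distinct. This gives a finite quotient of $\pi$ in which the image of $\pi_1(V\cap U)$ has index at least three. Let $p:Y\to X$ be a smooth projective compactification of the corresponding cover. Then $p^*Z_0$ has at least three connected components. Each has square zero, by the projection formula, so their classes are proportional by the Hodge index theorem.

By Totaro's theorem \cite[Theorem 2.1]{To}, three disjoint connected effective divisors with proportional classes are rational multiples of fibres of a morphism with connected fibres from $Y$ to a curve. Some general fibre lies in $p^{-1}(V)$. Its monodromy fixes $\xi$ and so is not dense. Thus $p^*\rho$ comes from a curve, and we apply Lemma \ref{descent}(a).
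\end{proof}

In the second case we first find a foliation.

\begin{lem}\label{line}
Suppose that $e>0$ and $Q(\eta')=0$. At each point of a dense open subset of $U$ there is a complex tangent line on which all forms in $E$ vanish and on which $\theta$ is nilpotent.
\end{lem}
\begin{proof}
We have $\DD''\theta=0$, and $\DD''^*\theta$ is a multiple of $\Lambda[\theta,\bar\theta]$, which is bounded. By Lemma \ref{poisson} there is a moderate $f$ such that $v=\theta-\DD''f$ is moderate and harmonic. If $v$ vanishes on a vector $\zeta$ of type $(1,0)$, then $\theta(\zeta)=[\theta(\zeta),f]$, so $\theta(\zeta)$ is nilpotent. In particular $v\ne0$, by Proposition \ref{point}(iii).

For a harmonic $1$-form $u$, the equation $\DD''u=0$ gives
\begin{equation}\label{types}
[\theta,u^{1,0}]=0,\qquad[\theta,u]=-\DD''u^{1,0}.
\end{equation}
So for $u\in E$ we have $[v,u]=-\DD''(u^{1,0}+[f,u])$ and $\Pi[v,u]=0$. By (\ref{Huv}), $q(v\otimes Jv,HM')=0$. On the other hand $Q(M')\ge0$ by Lemma \ref{interior}, so $\Pi M'=\Pi\eta'\cdot I/n$ by Lemma \ref{casimir}. Therefore
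$$\int_U(v\wedge Jv)\wedge\eta'=0 .$$
The forms $v$ and $u_i$ are killed by $\DD'$ and $\DD''$, so they are real analytic and are non-zero on a dense open set. At a point of this set, (\ref{quat}) shows that all their scalar components lie in one quaternionic line, spanned by some $\beta=\phi+\bar\psi$. There $(v\wedge Jv)$ is a positive multiple of $\beta\wedge J\beta$.

Let $\sigma$ be the $(2,0)$-part of $(v\wedge Jv)$. It is holomorphic. We have $v^{1,0}=\theta-[\theta,f]$ and $(Jv)^{1,0}=i\partial\bar f$. The first equation of (\ref{types}), applied to $Jv$, shows that the term $[\theta,f]$ does not contribute to $\sigma$. Hence
$$\sigma=i(\theta\wedge\partial\bar f)=-i\,\partial(\theta,\bar f).$$
Stokes' formula gives $\int\sigma\wedge\bar\sigma=0$, so $\sigma=0$. By (\ref{bJb}) this means $\phi\wedge\psi=0$. The common kernel of $\phi$ and $\psi$ is the required line.
\end{proof}

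The use of spectral forms in the next proof follows Simpson \cite{Si1} and Zuo \cite{Zu}.

\begin{prop}\label{pencil2}
If $e>0$ and $Q(\eta')=0$, then $\rho$ comes from a curve.
\end{prop}
\begin{proof}
Choose a smooth projective surface $Y$ and a generically finite surjection $p:Y\to X$ such that the eigenvalues $\lambda_i$ of $\ad\theta$ are rational $1$-forms on $Y$ and $p^{-1}(D)$ has normal crossings. Put $Y^\circ=p^{-1}(U)$. By (H1) and the Schwarz lemma, $p^*\theta$ is bounded for a metric of Poincar\'e type on $Y^\circ$. So the $\lambda_i$ are holomorphic on $Y$. One of them, $\lambda$, is non-zero, and $\lambda\wedge\lambda_i=0$ by Lemma \ref{line}.

We claim that $\lambda$ vanishes on the fibres of a pencil on $Y$. If the $\lambda_i$ span a space of dimension at least two, this is the theorem of Castelnuovo and de Franchis. So assume that they are constant multiples of $\lambda$. Let $A$ be the quotient of the Albanese variety of $Y$ by the largest abelian subvariety on which $\lambda$ vanishes. The map $Y\to A$ contracts every curve on which $\lambda$ restricts to zero. If its image is a curve, the claim follows.

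Suppose that the image is a surface. Let $\Sigma$ be a general hyperplane section of the normal surface in the Stein factorization, viewed as a curve in $Y$, and put $\Sigma^\circ=\Sigma\cap Y^\circ$. The map $\pi_1(\Sigma^\circ)\to\pi_1(Y^\circ)$ is onto \cite{GM}. The curve $\Sigma$ avoids the zeros of $\lambda$. It meets $p^{-1}(D)$ only at smooth points where the restriction of $\lambda$ to $p^{-1}(D)$ is non-zero.

Along $\Sigma^\circ$, let $\Theta$ be the projector of $p^*\tg$ onto the generalized eigenspace of $\ad\theta$ for $\lambda$. It is a fixed polynomial in $\ad\theta(\zeta)/\lambda(\zeta)$, for any local holomorphic vector field $\zeta$ on $Y$ with $\lambda(\zeta)\ne0$. Hence $\DD''\Theta=0$. Near a puncture we can take $\zeta$ tangent to $p^{-1}(D)$, so $\Theta$ is bounded. On $\Sigma^\circ$ we have
$$i\partial\bar\partial|\Theta|^2=(\DD'\Theta\wedge J\DD'\Theta)\ge0 .$$
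A bounded subharmonic function on $\Sigma^\circ$ is constant, so $\Theta$ is flat. It is not the identity, since $0$ is also an eigenvalue. This contradicts the irreducibility of $p^*\tg$ on $\Sigma^\circ$ and proves the claim.

Let $F$ be a general fibre of the pencil in $Y^\circ$. By Lemma \ref{line}, the forms in $\T$ vanish on $F$. Their classes inject into $H^1(Y^\circ,p^*\tg)$, since $\pi_1(Y^\circ)$ has image of finite index in $\pi$. If $\rho$ were dense on $F$, we would have $H^0(F,p^*\tg)=0$. The inflation-restriction sequence would then make $H^1(Y^\circ,p^*\tg)\to H^1(F,p^*\tg)$ injective, contradicting $\T\ne0$. So $p^*\rho$ comes from a curve, and we apply Lemma \ref{descent}(a).
\end{proof}

Now take a component of $\M(U,G)$ of dimension greater than $c(G)$, and suppose that it lies in no $\M_f$. Remove from it the finitely many sets $\M_f$, and let $R_0\subset R$ be the preimage of what remains. Choose $\rho\in R_0$ by Proposition \ref{point}. Then $e+m\ge\dim\T+\dim P>c(G)$. By Propositions \ref{alternative}, \ref{pencil1} and \ref{pencil2}, $\rho$ comes from a curve. This contradiction proves Theorem \ref{main}.

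\section{The bound is of the right order}

We prove Theorem \ref{example} by means of Katz's middle convolution \cite{Ka2}. Let $k=\lfloor r/2\rfloor$, fix a set $S=\{s_1,\dots,s_r\}\subset\C$, and put
$$U=\{(z_1,z_2)\in(\C\setminus S)^2:\ z_1\ne z_2\}.$$

Consider the irreducible local systems $L$ of rank $k$ on $\C\setminus S$ whose local monodromies $A_i$ are pseudo-reflections, with $\det A_i=\lambda_i$, and for which $A_1\cdots A_r$ is a scalar $\mu$. Pseudo-reflections form a variety of dimension $2k-1$. At an irreducible tuple the product map to $PGL_k$ is a submersion, even when the conjugacy classes of the factors are fixed. So these local systems depend on $r(2k-1)-2(k^2-1)$ parameters. The Jordan--Pochhammer systems give such tuples of length $k+1$ with general determinants. By the submersion property we can append any pseudo-reflections close to the identity. Hence there is an irreducible family of the above dimension on which the $\lambda_i$ are algebraically independent.

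Take one more parameter $\alpha_1$, and define $\alpha_2$ by $\alpha_1\alpha_2\mu=1$. For $z\in U$ let $L_z$ be the twist of $L$ by the rank one system with monodromy $\alpha_1$ at $z_1$ and $\alpha_2$ at $z_2$. It is unramified at infinity. The groups $IH^1(\PP^1,L_z)$ have dimension $(r+2k)-2k=r$ and form a local system $\mathbb V$ on $U$. We take all parameters very general.

For fixed $z_2$, the system $\mathbb V$ is the middle convolution, with parameter $\alpha_1$, of the twist of $L$ at $z_2$. By \cite[Chapters 2 and 6]{Ka2} it is irreducible and has the following local monodromies:
\begin{itemize}
\item at $z_1=s_i$, a pseudo-reflection of determinant $\alpha_1\lambda_i$;
\item at $z_1=z_2$, a semisimple matrix with eigenvalues $1$ and $\alpha_1\alpha_2$;
\item at infinity, the scalar $\alpha_1^{-1}$.
\end{itemize}
Each of these generates a group with connected Zariski closure. So the Zariski closure of the monodromy group is connected and irreducible, and it contains the matrices ${\rm diag}(x,1,\dots,1)$. By Kostant's theorem it is $GL_r$ \cite[Chapter 1]{Ka1}.

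The monodromies around $z_1=s_1$ and $z_2=s_2$ commute. They are pseudo-reflections whose determinants $\alpha_1\lambda_1$ and $\alpha_2\lambda_2$ are multiplicatively independent. As $r\ge3$, they generate a copy of $\Z^2$ in $PGL_r$. Abelian subgroups of a hyperbolic orbifold group are cyclic, so the projectivization of $\mathbb V$ does not come from a curve.

Finally, every local monodromy at a finite point has the eigenvalue $1$. So the projectivization determines the restriction of $\mathbb V$ to a line $z_2={\rm const}$ up to finitely many choices. This restriction determines $\alpha_1$, and then $L$, because middle convolution is invertible. Our family in $\M(U,PGL_r)$ therefore has dimension
$$r(2k-1)-2(k^2-1)+1=\lfloor r^2/2\rfloor-r+3 .$$
This proves Theorem \ref{example}. For $r=3$ it is the four-parameter family of Appell's function $F_1$.

\section{Arrangements and finite orbits}

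It remains to prove Theorem \ref{appl}.

(a) The Stein factorization of the given morphism is a pencil $f$ such that $\pi_f$ maps onto a free group of rank two. So $\dim\M_f\ge r^2-1\ge c(PGL_r)$, and Theorem \ref{main} applies.

(b) A general plane section has the same $\pi$ and the same $\mu$, so we may assume that $U\subset\PP^2$. If $\mu\ge3$, projection from a point of multiplicity $\mu$ gives a pencil with $\dim\M_f=(\mu-2)\dim G$. Since $c(G)\le2\dim G$, it is enough to bound $\dim\M_f$ for all $f$.

A pencil $f$ is given by a linear pencil of plane curves of some degree $d$, with irreducible general member. Call a member special if it lies over a puncture or an orbifold point. If there are $s$ special members, then $\pi_f$ has $s-1$ generators, and $\dim\M_f\le(s-2)\dim G$. For $d=1$ we have $s\le\mu$.

For $d\ge2$ we show that $s\le5$, by the method of Pereira and Yuzvinsky \cite{PY}. Suppose that the $i$-th special member contains $l_i$ lines of the arrangement, and that its support has degree $d-h_i$. All its other components are multiple. So $h_i\ge(d-l_i)/2$, and in particular $l_i+3h_i\ge d$. The pencil defines a foliation of degree $\delta\le2d-2-\sum h_i$. Its invariant lines lie in its inflection curve, which has degree $3\delta$. Therefore
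$$sd\le\sum l_i+3\sum h_i\le3\delta+3\sum h_i\le6d-6 ,$$
and $s\le5$.

(c) The pure mapping class group has countably many subgroups of finite index, and $Z$ is irreducible. So one such subgroup, which we may take torsion free, fixes $Z$ pointwise. Let $\mathcal C\to B$ be the universal punctured curve over the corresponding cover. Then $\pi_1(\Sigma)$ is normal in $\pi_1(\mathcal C)$, and conjugation by $\pi_1(\mathcal C)$ fixes every point of $Z$. A dense representation has trivial centralizer, so each point of $Z$ extends uniquely to $\pi_1(\mathcal C)$. Hence some irreducible subvariety of $\M(\mathcal C,G)$ dominates $Z$. Its dimension exceeds $c(G)$, so by Theorem \ref{main} it lies in some $\M_f$. This completes the proof of Theorem \ref{appl}.

\begin{thebibliography}{99}
\bibitem{AB} N. A'Campo and M. Burger, R\'eseaux arithm\'etiques et commensurateur d'apr\`es G. A. Margulis, {\it Invent. Math.} {\bf 116}, 1994, 1--25.
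\bibitem{AY} H. Araki and S. Yamagami, An inequality for Hilbert--Schmidt norm, {\it Comm. Math. Phys.} {\bf 81}, 1981, 89--96.
\bibitem{Ar} D. Arapura, Geometry of cohomology support loci for local systems I, {\it J. Algebraic Geom.} {\bf 6}, 1997, 563--597.
\bibitem{ACM} E. Artal Bartolo, J. I. Cogolludo-Agust\'{\i}n and D. Matei, Characteristic varieties of quasi-projective manifolds and orbifolds, {\it Geom. Topol.} {\bf 17}, 2013, 273--309.
\bibitem{BF} J.-L. Brylinski and P. A. Foth, Moduli of flat bundles on open K\"ahler manifolds, {\it J. Algebraic Geom.} {\bf 8}, 1999, 147--168.
\bibitem{CS} K. Corlette and C. Simpson, On the classification of rank-two representations of quasiprojective fundamental groups, {\it Compos. Math.} {\bf 144}, 2008, 1271--1331.
\bibitem{De} P. Deligne, Th\'eorie de Hodge II, {\it Publ. Math. IH\'ES} {\bf 40}, 1971, 5--57.
\bibitem{EK} H. Esnault and M. Kerz, Local systems with quasi-unipotent monodromy at infinity are dense, {\it Israel J. Math.} {\bf 257}, 2023; arXiv:2101.00487.
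\bibitem{Fu} A. Fujiki, Hyperk\"ahler structure on the moduli space of flat bundles, {\it Lecture Notes in Math.} {\bf 1468}, Springer, 1991, 1--83.
\bibitem{GM} M. Goresky and R. MacPherson, {\it Stratified Morse Theory}, Springer, 1988.
\bibitem{JZ} J. Jost and K. Zuo, Harmonic maps of infinite energy and rigidity results for representations of fundamental groups of quasiprojective varieties, {\it J. Differential Geom.} {\bf 47}, 1997, 469--503.
\bibitem{Ka1} N. Katz, {\it Exponential Sums and Differential Equations}, Princeton Univ. Press, 1990.
\bibitem{Ka2} N. Katz, {\it Rigid Local Systems}, Princeton Univ. Press, 1996.
\bibitem{KMP} P. Kravchuk, D. Maz\'a\v c and S. Pal, Automorphic spectra and the conformal bootstrap, {\it Comm. Amer. Math. Soc.} {\bf 4}, 2024, 1--63.
\bibitem{Le} D. R. Lewis, Finite dimensional subspaces of $L_p$, {\it Studia Math.} {\bf 63}, 1978, 207--212.
\bibitem{LPT} F. Loray, J. V. Pereira and F. Touzet, Representations of quasi-projective groups, flat connections and transversely projective foliations, {\it J. \'Ec. polytech. Math.} {\bf 3}, 2016, 263--308.
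\bibitem{Mo1} T. Mochizuki, Asymptotic behaviour of tame nilpotent harmonic bundles with trivial parabolic structure, {\it J. Differential Geom.} {\bf 62}, 2002, 351--559.
\bibitem{Mo2} T. Mochizuki, Kobayashi--Hitchin correspondence for tame harmonic bundles and an application, {\it Ast\'erisque} {\bf 309}, 2006; Proposition 11.20 in arXiv:math/0411300.
\bibitem{PY} J. V. Pereira and S. Yuzvinsky, Completely reducible hypersurfaces in a pencil, {\it Adv. Math.} {\bf 219}, 2008, 672--688.
\bibitem{Si1} C. Simpson, The ubiquity of variations of Hodge structure, {\it Proc. Sympos. Pure Math.} {\bf 53}, 1991, 329--348.
\bibitem{Si2} C. Simpson, Higgs bundles and local systems, {\it Publ. Math. IH\'ES} {\bf 75}, 1992, 5--95.
\bibitem{Si3} C. Simpson, Mixed twistor structures, arXiv:alg-geom/9705006.
\bibitem{To} B. Totaro, The topology of smooth divisors and the arithmetic of abelian varieties, {\it Michigan Math. J.} {\bf 48}, 2000, 611--624.
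\bibitem{Ve} M. Verbitsky, Hyperholomorphic bundles over a hyperk\"ahler manifold, {\it J. Algebraic Geom.} {\bf 5}, 1996, 633--669.
\bibitem{Zu} K. Zuo, Factorizations of nonrigid Zariski dense representations of $\pi_1$ of projective algebraic manifolds, {\it Invent. Math.} {\bf 118}, 1994, 37--46.
\end{thebibliography}
\end{document}
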